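\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathfrak G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\Span}{\operatorname{Span}}

\begin{document}

\title{Nodal Domains of Many-Electron Ground States}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ceperley's conjecture says that the ground state of interacting fermions in three dimensions has only two nodal domains. We prove it for electrons with Coulomb repulsion, for any particle number and spin, and for an open and dense set of external one-body potentials. Moreover, a single arbitrarily small Schwartz potential, added to the nuclear attraction, makes the conjecture true for all atoms and molecules at once, whatever the charges and positions of the nuclei. With no added potential we prove the conjecture for all closed-shell atoms and molecules at weak repulsion. The main new ingredient is that, because of the Coulomb repulsion, no crossing of nodal hypersurfaces is stable under one-body perturbations.
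\end{abstract}
\maketitle

\section{Introduction}
\subsection{Motivation and results}
Consider $N$ electrons in an external potential $v$, with Hamiltonian
\begin{equation}\label{H}
H(v)=-\Delta+V,\qquad
V(\bx)=\sum_{j=1}^N v(x_j)+\sum_{1\le i<j\le N}\frac{\lambda}{|x_i-x_j|}.
\end{equation}
Here $\bx=(x_1,\dots,x_N)\in\R^{3N}$, and $\lambda=1$ unless otherwise stated. A molecule with charges $Z_\ell>0$ at distinct points $X_\ell\in\R^3$ corresponds to
\begin{equation}\label{mol}
v_p(x)=-\sum_{\ell=1}^L\frac{Z_\ell}{|x-X_\ell|},\qquad
p=(Z_1,\dots,Z_L,X_1,\dots,X_L)\in\R^{4L}.
\end{equation}
We allow $L=0$. More generally, $v$ may be any real function in the closure $\cV$ of $C_0^\infty(\R^3)$ in $L^{5/2}+L^\infty$. This space contains every $v_p$.

Let the first $N_1$ electrons have spin up and the other $N_2=N-N_1$ spin down. The group $\G=\mathfrak S_{N_1}\times\mathfrak S_{N_2}$ acts on $\R^{3N}$ by permuting the electrons. The Pauli principle restricts $H(v)$ to the space $\mathcal H$ of $\psi\in L^2(\R^{3N})$ which are \emph{antisymmetric}, that is,
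\[
\psi(g\bx)=\operatorname{sgn}(g)\,\psi(\bx),\qquad g\in\G .
\]
We always assume $\max(N_1,N_2)\ge2$, since otherwise the ground state is positive. The operator $H(v)$ is self-adjoint on $\mathcal H\cap W^{2,2}$. Let $E(v)$ and $E_\infty(v)$ be the infima of its spectrum and of its essential spectrum. The set of binding potentials,
\[
\cV_b=\{v\in\cV : E(v)<E_\infty(v)\},
\]
is open. By Zhislin's theorem \cite{Zh} it contains all neutral and positively charged molecules. Eigenfunctions are continuous, and we take them real. The \emph{nodal domains} of $\psi$ are the connected components of $\{\psi\ne0\}$.

Much is known about $\psi$ near the singularities of $V$. Kato \cite{Kato} found the cusp conditions. Fournais, M.~and T.~Hoffmann-Ostenhof and \O stergaard S\o rensen \cite{Sharp} showed that $\psi$ is the product of a universal Jastrow factor and a $C^{1,1}$ function, and deduced that $\nabla\psi$ is locally Lipschitz on the zero set of $\psi$. Later they determined the analytic structure at two-particle coalescences \cite{KS}. A Jastrow factor is positive, however, and says nothing about where the zeros are. The zero set is the other ingredient of a quantum Monte Carlo computation. Once it is known, the fermionic problem becomes a Dirichlet problem with a positive solution; see \cite{CJL}.

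The first global question about the zero set is how many nodal domains it bounds. Ceperley \cite{Cep} proved that $\G$ permutes the nodal domains of a ground state transitively. Their number therefore lies between $2$ and $N_1!\,N_2!$, and in one space dimension the upper bound is attained. For free fermions in two and three dimensions he found numerically only two domains. The assertion that this is the rule for interacting fermions is known as Ceperley's conjecture, or the two nodal domains conjecture \cite{Br,Mi}.

Mitas \cite{Mi} established it for closed shells in several solvable models of non-interacting spin-polarised particles, and showed that suitable correlated trial functions have two domains. There is also numerical evidence for light atoms \cite{BCR,Br}. We know of no earlier rigorous result for exact Coulombic ground states with arbitrary $N$. Any proof must use the repulsion: if $\lambda=0$ and $N_1,N_2\ge2$, a non-degenerate ground state is a product of two determinants and has at least four nodal domains, for every $v$.

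The following notion also makes sense for excited states.

\begin{defn}
Let $\G^+$ be the group of even elements of $\G$. A continuous antisymmetric function $f$ is \emph{linked} if some component of $\{f>0\}$ is invariant under $\G^+$.
\end{defn}

By Ceperley's result, a ground state is linked if and only if it has exactly two nodal domains. Our main theorem is the following; $\cS$ denotes the real Schwartz space on $\R^3$.

\begin{thm}\label{main}\
\begin{enumerate}[\rm (i)]
\item The set of $v\in\cV_b$ for which every ground state of $H(v)$ has exactly two nodal domains is open and dense in $\cV_b$.
\item There is a dense $G_\delta$ subset of $\cS$ such that, for each $w$ in this set, the following holds simultaneously for all $N_1,N_2,L$ and all $p$. Every eigenfunction of $H(v_p+w)$ with eigenvalue below the essential spectrum is linked. In particular, if $v_p+w\in\cV_b$, every ground state has exactly two nodal domains.
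\end{enumerate}
\end{thm}

\begin{rem}\
\begin{enumerate}[\rm (i)]
\item The interaction is exactly Coulombic and need not be weak. The eigenvalues may be degenerate.
\item Part (ii) says much more than density. The same $w$ works for every geometry, so no exceptional potential is met as the nuclei move, not even at level crossings.
\item Uhlenbeck \cite{Uh} showed that generic eigenfunctions have regular zero sets, and our use of Sard's theorem follows hers. Her argument needs perturbations which are arbitrary functions on configuration space. Here only a function of three variables is varied, and the case $\lambda=0$ shows that this is not always enough. Theorem~\ref{response} overcomes this difficulty.
\item Exceptions can occur, at least for excited states in a trap. Let $N=N_1=3$ and $v=|x|^2$. Some eigenfunctions are a Gaussian in the centre of mass times an antisymmetric function of the three distances $|x_i-x_j|$. They vanish on all isosceles triangles, so they are not linked.
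\item We do not prove that $w=0$ is allowed in (ii). For a given unperturbed molecule with $\lambda=1$ the conjecture remains open in general.
\end{enumerate}
\end{rem}

For weak repulsion no perturbation is needed. Let $e_1<e_2\le e_3\le\cdots$ be the negative eigenvalues of $-\Delta+v_p$ on $L^2(\R^3)$. We say that the \emph{shells are closed} if $e_n<e_{n+1}$ for each non-zero $n\in\{N_1,N_2\}$.

\begin{thm}\label{weak}
Let $v=v_p$ with $L\ge1$, and assume that the shells are closed. Then there is $\lambda_0>0$ such that for $0<\lambda<\lambda_0$ the ground state of \eqref{H} has exactly two nodal domains. For $\lambda=0$ it has exactly four if $N_1,N_2\ge2$, and two otherwise.
\end{thm}

By scaling, small $\lambda$ corresponds to $\lambda=1$ with charges $Z_\ell/\lambda$ at the points $\lambda X_\ell$. The theorem therefore covers, for example, all neon-like ions of large charge. Its proof shows that the electron-electron cusp is what merges the four domains into two.

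\subsection{Organisation of the paper}
Subsection~\ref{known} recalls the known facts that we use. Subsection~\ref{new} contains the two new tools: a topological criterion for being linked (Proposition~\ref{tree}) and a theorem on the linear response of eigenfunctions (Theorem~\ref{response}). The latter is proved in Subsection~\ref{proofresponse}. Theorems~\ref{main} and \ref{weak} are proved in Section~\ref{proofs}. The two appendices deal with Slater determinants and are needed only for Theorem~\ref{weak}.

\subsection{Notation}
For a function $w$ on $\R^3$ put $\widehat w(\bx)=\sum_jw(x_j)$. Given the nuclei, $\Sigma\subset\R^{3N}$ is the set where an electron coincides with a nucleus or with another electron. Its complement $\Omega$ is open and connected.

A \emph{singular zero} of $f$ is a point where $f=0$ and $\nabla f=0$. A set is \emph{thin} if it lies in a countable union of smooth submanifolds of codimension at least $3$. For instance, $\Sigma$ is thin. `Analytic' means real analytic.

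For $\xi\in\C^3$ we write $\xi^2=\xi_1^2+\xi_2^2+\xi_3^2$, and we call $\xi$ \emph{null} if $\xi^2=0$. Since the polynomial $\xi^2$ is irreducible,
\begin{equation}\label{cone}
\text{no product of non-zero linear forms vanishes at all null }\xi .
\end{equation}

\section{Singular zeros and linear response}
\subsection{Known results}\label{known}
We include the short proofs. The first lemma is Ceperley's tiling theorem \cite{Cep}; see also \cite{CJL}.

\begin{lem}\label{tiling}
Let $v\in\cV$ and $\lambda\ge0$. Then $\G$ acts transitively on the nodal domains of any ground state $\psi$. Hence $\psi$ is linked if and only if it has exactly two nodal domains.
\end{lem}
\begin{proof}
Let $U$ be the union of the images of one nodal domain under $\G$. Then $\psi1_U\in\mathcal H\cap W^{1,2}$, with gradient $1_U\nabla\psi$. Testing the eigenvalue equation with $\psi1_U$ shows that this function is also a ground state.

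For one-body and pair potentials in $L^q_{\rm loc}(\R^3)$ with $q>2$, a non-zero eigenfunction cannot vanish on a set of positive measure \cite{Ga}. So $U$ contains every nodal domain. The last statement follows because $\G^+$ has index two.
\end{proof}

A function $f$ is linked if and only if some point $\bx$ can be joined to each $g\bx$, $g\in\G^+$, by a path in $\{f>0\}$. Being linked is therefore an open condition in the supremum norm. We combine this with the following compactness property.

\begin{lem}\label{compact}
Let $v_n\to v$ in $\cV$ and $\varepsilon>0$. Let $\psi_n$ be normalised eigenfunctions of $H(v_n)$ with eigenvalues $E_n\le E_\infty(v_n)-\varepsilon$. Then, along a subsequence, $E_n\to E\le E_\infty(v)-\varepsilon$ and $\psi_n\to\psi$ in $L^2$ and uniformly, where $H(v)\psi=E\psi$.
\end{lem}
\begin{proof}
We have $H(v_n)\to H(v)$ in the operator norm from $W^{2,2}$ to $L^2$. Hence $E(v_n)\to E(v)$ and $E_\infty(v_n)\to E_\infty(v)\le0$. Along a subsequence $E_n\to E$ and $(H(v)-E)\psi_n\to0$. As $E<E_\infty(v)$, a further subsequence converges in $L^2$.

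The eigenfunctions are bounded and continuous \cite{Si}. Let $R=(-\Delta+\kappa)^{-1}$ with $\kappa\ge1$. Then $f=\psi_n-\psi$ satisfies
\[
f=\kappa Rf+R(E-V)f+R(E_n-E-V_n+V)\psi_n .
\]
H\"older's inequality in $\R^3$ gives $\|R|\widehat w|\|_\infty\le C\kappa^{-2/5}\|w\|_{L^{5/2}+L^\infty}$, and similarly for the pair terms. Fix $\kappa$ so large that $\|R|E-V|\|_\infty\le\frac14$. Write the kernel of $\kappa R$ as a function of $L^1$-norm at most $\frac14$ plus a function in $L^2$. This gives
\[
\|f\|_\infty\le\tfrac12\|f\|_\infty+C\|f\|_2+o(1)\big(\|f\|_\infty+\|\psi\|_\infty\big),
\]
so $\|f\|_\infty\to0$.
\end{proof}

Next we recall Hunziker's method \cite{Hu}. Let $\theta_t$, for $t$ near $0$ in a Euclidean space, be a smooth family of diffeomorphisms of $\R^3$. Assume that $\theta_0$ is the identity and that every $\theta_t$ is the identity outside a fixed compact set. Define unitary operators on $\mathcal H$ by
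\[
(U_tf)(\bx)=f(\theta_t(x_1),\dots,\theta_t(x_N))\prod_j\big(\det D\theta_t(x_j)\big)^{1/2}.
\]

\begin{lem}\label{twist}
Let $p(t)$ have charges depending smoothly on $t$, and nuclei at the points $\theta_t(X_\ell)$. Let $w\in\cS$. Then $U_tH(v_{p(t)}+w)U_t^{-1}$ is a $C^\infty$ function of $t$ with values in the bounded operators from $W^{2,2}$ to $L^2$. It is affine in $w$, and its $t$-derivatives are continuous in $(t,w)$.
\end{lem}
\begin{proof}
The Laplacian becomes a second order operator with smooth coefficients. Each Coulomb term is multiplied by $|x-x'|/|\theta_t(x)-\theta_t(x')|$, which is smooth in $t$ with values in $L^\infty$.
\end{proof}

For the rest of this section we fix $H=H(v_p+w_0)$ with $w_0\in\cS$ \emph{analytic}. We also fix an eigenvalue $E$ below the essential spectrum and an eigenfunction $\psi\neq0$. Let $\Pi$ be the eigenprojection, and put
\[
\cL=-\Delta+V-E,\qquad G=(H-E)^{-1}(1-\Pi).
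\]
The next lemma is a version of the smoothness of the electron density \cite{Smooth}. The method of proof is Jecko's \cite{Je}.

\begin{lem}\label{density}
Let $u\in\Ran\Pi$, or let $u=Gf$ with $f\in\mathcal H\cap C_0^\infty$. Define $\sigma\in L^1(\R^3)$ by $\int\sigma w=\langle u,\widehat w\psi\rangle$. Then $\sigma$ is $C^\infty$ away from the nuclei.
\end{lem}
\begin{proof}
Take $\theta_t(x)=x+t\zeta(x)$ with $t\in\R^3$. Here $\zeta\in C_0^\infty$ vanishes at the nuclei and equals $1$ near a given closed ball $B$ containing no nucleus.

Both $\Pi$ and $G$ are contour integrals of the resolvent. By Lemma~\ref{twist}, $U_t\Pi U_t^{-1}$ and $U_tGU_t^{-1}$ are smooth in $t$. So is $U_tf$ for $f\in C_0^\infty$, and every element of $\Ran\Pi$ is of the form $\Pi f$ with such an $f$. Hence $U_tu$ and $U_t\psi$ are smooth in $t$ with values in $L^2$.

For $w\in C_0^\infty(B)$ and small $t$ we have
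\[
\int\sigma(x)w(x-t)\,dx=\langle U_tu,\widehat w\,U_t\psi\rangle .
\]
Differentiating at $t=0$ gives $|\int\sigma\,\partial^\alpha w|\le C_\alpha\|w\|_\infty$ for every $\alpha$.
\end{proof}

Finally, $\psi$ is analytic in $\Omega$. The set $\cC$ of its singular zeros in $\Omega$ is an analytic set, so it has a locally finite stratification by connected analytic submanifolds \cite{BM}. Every stratum has codimension at least $2$. Indeed, an analytic solution of $\cL\psi=0$ with zero Cauchy data on a hypersurface vanishes identically. The strata of codimension $2$ are the crossings of nodal hypersurfaces.

\subsection{New results}\label{new}
Let $B\subset\R^d$ be open and convex. Given three points $\by_0,\by_1,\by_2\in B^N$, we call the union of triangles
\[
Y=\bigcup_{g_0,g_1,g_2\in\G}\operatorname{conv}\{g_0\by_0,g_1\by_1,g_2\by_2\}
\]
a \emph{web}. By the parametric transversality theorem, for almost every triple all faces of these triangles are transversal to a given countable family of submanifolds. So almost every web misses a given thin set. When $B=\R^3$, almost every web lies in $\Omega$ and meets $\cC$ in a compact discrete set, that is, in finitely many points.

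\begin{prop}\label{tree}
Let $f$ be continuous and antisymmetric on $B^N$. Assume that $f$ is $C^2$ near a web $Y$ and has no singular zero on $Y$. Then $f$ is linked.
\end{prop}
\begin{proof}
The join $J=\G*\G*\G$ is a connected and simply connected two-dimensional complex with a $\G$-action. The web is the image of the equivariant map $\iota:J\to B^N$ given by $\sum t_ig_i\mapsto\sum t_ig_i\by_i$.

For $\varepsilon>0$ cover $J$ by the open sets $J_\pm=\{\pm f\circ\iota>-\varepsilon\}$. Form the bipartite graph whose vertices are the components of $J_+$ and the components of $J_-$, with an edge whenever two of them intersect. This graph is the nerve of a cover by connected open sets. It is therefore connected, and its fundamental group is a quotient of $\pi_1(J)$. Thus it is a tree.

The finite group $\G^+$ acts on this tree. It preserves the finite subtree spanned by an orbit, and hence the central vertex or edge of that subtree. Since it also preserves the two types of vertices, it fixes a vertex. Odd elements exchange the types and normalise $\G^+$. So $\G^+$ preserves a component of $J_+$. The image $K$ of this component is a connected $\G^+$-invariant subset of $Y\cap\{f>-\varepsilon\}$.

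It remains to push $K$ into $\{f>0\}$. By compactness there is $c>0$ with $|\nabla f|^2\ge c$ on $Y\cap\{|f|\le c\}$. The map $\Theta(\bx)=\bx+\delta\nabla f(\bx)$ commutes with $\G^+$. For a small $\delta>0$ it satisfies $f\circ\Theta\ge f+\frac\delta2|\nabla f|^2$ on $Y$. If $\varepsilon<\min(c,\delta c/2)$, then $\Theta(K)$ is a connected $\G^+$-invariant subset of $\{f>0\}$.
\end{proof}

To use this criterion we must remove the singular zeros of $\psi$ on a web by changing the one-body potential. Adding $w\in\cS$ to the potential changes $\psi$, to first order, by
\begin{equation}\label{chi}
\chi_w=-G\widehat w\psi,\qquad\text{which solves}\quad
\cL\chi_w=-\widehat w\psi+\Pi\widehat w\psi .
\end{equation}
This function is smooth in $\Omega$. For $\bx\in\Omega$ we define a linear functional on $\cS$ by
\[
\tau_\bx(w)=\chi_w(\bx),
\]
and extend it linearly to complex $w$.

\begin{thm}\label{response}
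For every finite set $A\subset\Omega$, the set
\[
\big\{\bx\in\Omega:\ \tau_\bx\in\Span\{\tau_\by:\by\in A\}\big\}
\]
is thin. In particular, $\{\bx\in\Omega:\tau_\bx=0\}$ is thin.
\end{thm}

\begin{rem}
The theorem fails for $\lambda=0$. A non-degenerate product of two determinants remains such a product under every one-body perturbation, so $\tau_\bx=0$ wherever both factors vanish.
\end{rem}

\subsection{Proof of Theorem~\ref{response}}\label{proofresponse}
We test $\tau_\bx$ with rapidly oscillating potentials. Fix an electron $j$. For $\xi\in\C^3$ put $T=2\xi\cdot\nabla_j$, and define $a_s=a_s^{(j)}(\bx,\xi)$ by
\begin{equation}\label{rec}
a_{-1}=0,\qquad a_0=\psi,\qquad a_s=Ta_{s-1}+\xi^2\cL a_{s-2}\quad(s\ge1).
\end{equation}
Each $a_s$ is analytic in $\bx\in\Omega$ and is a homogeneous polynomial of degree $s$ in $\xi$. The theorem follows from two lemmas.

\begin{lem}\label{wkb}
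Let $\bx\in\Omega$, and let $\omega\in\R^3$ be a unit vector. Put $w_\kappa(x)=\zeta(x)e^{i\kappa\omega\cdot x}$, where $\zeta\in C_0^\infty(\R^3)$ vanishes near the nuclei. Then, as $\kappa\to\infty$:
\begin{enumerate}[\rm (i)]
\item If $\zeta=0$ near $x_1,\dots,x_N$, then $\tau_\bx(w_\kappa)=O(\kappa^{-\infty})$.
\item If $\zeta=1$ near $x_j$ and $\zeta=0$ near the other $x_i$, then
\[
\tau_\bx(w_\kappa)\sim-e^{i\kappa\omega\cdot x_j}\sum_{s\ge0}\kappa^{-2-s}a_s^{(j)}(\bx,i\omega).
\]
\end{enumerate}
\end{lem}

\begin{lem}\label{rigid}
The set $\mathcal Z$ of those $\bx\in\Omega$ for which $a^{(j)}_s(\bx,\xi)=0$ for all $j$, $s$ and $\xi$ is thin.
\end{lem}

We first deduce the theorem. Let $A'\subset\R^3$ be the finite set of electron positions occurring in $A$. The configurations with some $x_j\in A'$ form a thin set. Let $\bx$ be any other point with $\tau_\bx\in\Span\{\tau_\by:\by\in A\}$.

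For each $j$ choose $\zeta$ as in Lemma~\ref{wkb}(ii), vanishing also near $A'$. Part (i), applied at the points of $A$, gives $\tau_\bx(w_\kappa)=O(\kappa^{-\infty})$. Part (ii) then gives $a_s^{(j)}(\bx,i\omega)=0$ for all $s$ and $\omega$. Since the $a_s^{(j)}$ are homogeneous polynomials in $\xi$, we get $\bx\in\mathcal Z$. By Lemma~\ref{rigid} this proves Theorem~\ref{response}.

\begin{proof}[Proof of Lemma~\ref{wkb}]
Consider (ii). In a small ball $B\subset\Omega$ around $\bx$ we have $\widehat w_\kappa=e^{i\kappa\omega\cdot x_j}$. With $\xi=i\omega$,
\[
\cL\big(e^{i\kappa\omega\cdot x_j}a\big)=e^{i\kappa\omega\cdot x_j}(\kappa^2-\kappa T+\cL)a .
\]
For $M\ge1$ define on $B$
\[
r=\chi_{w_\kappa}+e^{i\kappa\omega\cdot x_j}\sum_{s<M}\kappa^{-2-s}a_s .
\]
By \eqref{chi} and \eqref{rec}, $\cL r=\Pi\widehat w_\kappa\psi+O(\kappa^{-M})$ uniformly in $B$. By Lemma~\ref{density} the finitely many coefficients of $\Pi\widehat w_\kappa\psi$ are $O(\kappa^{-\infty})$. Hence $\cL r=O(\kappa^{-M})$.

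Cutting off a local fundamental solution of $\cL$ gives a compactly supported $e\in L^1(B)$ and $f\in C_0^\infty(B)$ with $\cL e=\delta_\bx+f$. Thus
\[
r(\bx)=\int e\,\cL r-\int fr .
\]
The first integral is $O(\kappa^{-M})$. In the second, the explicit oscillating terms of $r$ contribute $O(\kappa^{-\infty})$, by integration by parts. The remaining term is $\int f\chi_{w_\kappa}=-\langle G\tilde f,\widehat w_\kappa\psi\rangle$, where $\tilde f$ is the antisymmetric part of $f$. It is $O(\kappa^{-\infty})$ by Lemma~\ref{density}.

So $r(\bx)=O(\kappa^{-M})$ for every $M$, which proves (ii). The same argument with $r=\chi_{w_\kappa}$ proves (i).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{rigid}]
The conditions with $s=0,1$ show that $\mathcal Z\subset\cC$. On a stratum of codimension $2$ on which some $a_s^{(j)}(\cdot,\xi)$ is not identically zero, the zeros of that function form a thin set. So suppose that all $a_s^{(j)}$ vanish on an analytic submanifold $S$ of codimension $2$. We derive a contradiction, shrinking $S$ when necessary. As in Calder\'on's problem \cite{Ca}, we use null vectors. By \eqref{rec},
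\begin{equation}\label{null}
T^s\psi=0\quad\text{on }S,\quad\text{for all $j$, all $s$ and all null }\xi .
\end{equation}

\emph{Step 1: $S$ is fibred by surfaces.}
We may assume that $\psi$ vanishes to the same finite order $m$ at all points of $S$. The derivatives of order $m-1$ vanish along $S$. So the leading Taylor polynomial $P$ at $\bx\in S$ is a function on the normal plane of $S$. Being homogeneous in two variables, it is a product of linear forms.

Let $\pi_j$ be the orthogonal projection from the coordinate space $\R^3$ of the $j$-th electron to this plane. We may assume that each $\pi_j$ has constant rank on $S$. They are not all zero, and we label the electrons so that $\pi_1\ne0$. From now on $j=1$.

By \eqref{null} with $s=m$, we have $P(\pi_1\xi)=0$ for null $\xi$. By \eqref{cone}, $\pi_1$ cannot be onto, so it has rank one. Write $\bx=(x_1,y)$ with $y=(x_2,\dots,x_N)$. On $S$, the differential of $\bx\mapsto y$ has the two-dimensional kernel $\ker\pi_1$. By the constant rank theorem we may assume that the image of $S$ is a hypersurface $S'\subset\R^{3N-3}$, and that the fibre over each $y\in S'$ is a surface $F_y\subset\R^3$.

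\emph{Step 2: $\psi$ vanishes on $\Lambda=(\R^3\times S')\cap\Omega$.}
Fix $y\in S'$. Let $g\not\equiv0$ be analytic on the connected set $\{x_1:(x_1,y)\in\Omega\}$, and let $l$ be its least order of vanishing on $F_y$. This order is attained on an open part of $F_y$. On that part,
\begin{equation}\label{lead}
T^kg=0\quad(k<l),\qquad T^lg=c\,(b\cdot\xi)^l\quad\text{with }c\ne0,
\end{equation}
where $b$ is the unit normal of $F_y$. For $g=\psi(\cdot,y)$ this would contradict \eqref{null}. Hence $\psi=0$ on $\Lambda$.

\emph{Step 3: the terms containing $\cL$ twice.}
Let $\nu=(\nu_2,\dots,\nu_N)$ be the unit normal of $S'$. It does not depend on $x_1$. On $\Lambda$ put
\[
u=\partial_\nu\psi,\qquad h=\partial_\nu V .
\]
The operator $T$ is tangent to $\Lambda$ and commutes with $\partial_\nu$. In particular, every $T^k\psi$ vanishes on $\Lambda$.

From $\cL\psi=0$ we get $\cL T^r\psi=VT^r\psi-T^r(V\psi)$. By Leibniz' rule,
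\begin{equation}\label{one}
T^q\cL T^r\psi=-\sum_{k=1}^{q+r}c_k\,(T^kV)\,T^{q+r-k}\psi,
\qquad c_k=\binom{q+r}k-\binom qk .
\end{equation}
This also vanishes on $\Lambda$. Note that $c_1=r$.

If both $\phi$ and $\cL\phi$ vanish on $\Lambda$, then $\cL(g\phi)=-2\,\partial_\nu g\,\partial_\nu\phi$ on $\Lambda$ for every smooth $g$. Applying this to each term of \eqref{one} gives
\begin{equation}\label{two}
\cL T^q\cL T^r\psi=2\sum_{k=1}^{q+r}c_k\,(T^kh)\,T^{q+r-k}u\qquad\text{on }\Lambda .
\end{equation}

Since $\cC$ contains no hypersurface, there is $y\in S'$ with $u(\cdot,y)\not\equiv0$. Fix such a $y$. Let $F$ be a connected open part of $F_y$ on which \eqref{lead} holds for $g=u(\cdot,y)$. If $n+q+r=l+1$, then \eqref{lead} and \eqref{two} give
\begin{equation}\label{three}
T^n\cL T^q\cL T^r\psi=2r\,(Th)\,T^lu\qquad\text{on }F\times\{y\}.
\end{equation}

By \eqref{rec}, $a_s$ is the sum of all words of degree $s$ in the letters $T$ (of degree one) and $\xi^2\cL$ (of degree two), applied to $\psi$. The words containing $\cL$ at most once give zero on $\Lambda$. For $s=l+5$, those containing it twice are given by \eqref{three}. Thus, on $F\times\{y\}\subset S$ and for all $\xi\in\C^3$,
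\[
0=a_{l+5}=(\xi^2)^2\Big(C\,(\xi\cdot\nabla_1h)\,(b\cdot\xi)^l+\xi^2R(\xi)\Big),
\]
where $C\ne0$ and $R$ is a polynomial. We cancel the factor $(\xi^2)^2$ and then take $\xi$ null. By \eqref{cone}, $\nabla_1h=0$ on $F$.

\emph{Step 4: the Coulomb repulsion.}
For our fixed $y$,
\[
h(x_1)=\text{const}+\sum_{i=2}^N\frac{\nu_i\cdot(x_1-x_i)}{|x_1-x_i|^3}.
\]
This function is harmonic in $\R^3\setminus\{x_2,\dots,x_N\}$, and its gradient vanishes on the surface $F$. By uniqueness for the Cauchy problem it is constant. Letting $x_1\to x_i$ shows that $\nu_i=0$ for each $i$. This contradicts $|\nu|=1$.
\end{proof}

\section{Proofs of Theorems~\ref{main} and \ref{weak}}\label{proofs}
\subsection{Proof of Theorem~\ref{main}}
Fix $N_1$, $N_2$, $L$, a compact set $\mathcal P$ of parameters $p$, and $\varepsilon>0$. Let $\cX\subset\cS\times\mathcal P\times\mathcal H$ be the set of triples $(w,p,\psi)$ such that $\psi$ is a normalised eigenfunction of $H(v_p+w)$ which is \emph{not} linked and whose eigenvalue is at most $E_\infty(v_p+w)-\varepsilon$. Let $\operatorname{pr}:\cX\to\cS$ be the projection.

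The map $(w,p)\mapsto v_p+w$ is continuous into $\cV$. By Lemma~\ref{compact}, a sequence in $\cX$ whose projection converges has a subsequence converging in $\cX$. So $\operatorname{pr}$ is a closed map with compact fibres.

\begin{lem}\label{local}
Let $(w_0,p_0,\psi)\in\cX$ with $w_0$ analytic. Then this point has a closed neighbourhood $\mathcal O$ in $\cX$ such that $\operatorname{pr}(\mathcal O)$ has empty interior.
\end{lem}

We first complete the proof of the theorem. Suppose that the closed set $\operatorname{pr}(\cX)$ has an interior point. Finite sums of Hermite functions are dense in $\cS$, so it has an analytic interior point $w_0$. Cover the fibre over $w_0$ by the interiors of finitely many sets $\mathcal O_i$ from Lemma~\ref{local}.

Since $\operatorname{pr}$ is closed, these sets also cover the fibres over all $w$ near $w_0$. So a neighbourhood of $w_0$ is covered by the finitely many closed sets $\operatorname{pr}(\mathcal O_i)$, each with empty interior. This is impossible, and $\operatorname{pr}(\cX)$ is nowhere dense.

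Countably many choices of $(N_1,N_2,L,\mathcal P,\varepsilon)$ cover all cases. Baire's theorem and Lemma~\ref{tiling} now give (ii).

The set in (i) is open by Lemmas~\ref{tiling} and \ref{compact}. It is dense by (ii) with $L=0$, because $\cS$ is dense in $\cV$. It remains to prove the lemma.

\begin{proof}[Proof of Lemma~\ref{local}]
We use the notation of Section~2 for $H=H(v_{p_0}+w_0)$ and $\psi$. Let $\psi_1,\dots,\psi_\mu$ be a basis of $\Ran\Pi$, write $\psi=\sum c^0_a\psi_a$, and put $n=4L+\mu+1$. We shall use $n$ webs, so as to impose more conditions than there are parameters.

\emph{Step 1: choice of the webs.}
We choose webs $Y^1,\dots,Y^n\subset\Omega$ one after another, so that each set $A^i=Y^i\cap\cC$ is finite and
\[
\tau_\bx\notin\Span\{\tau_\by:\by\in A^1\cup\dots\cup A^{i-1}\}\qquad\text{for all }\bx\in Y^i .
\]
This is possible by Theorem~\ref{response}. For every choice of points $\by^i\in A^i$, the functionals $\tau_{\by^1},\dots,\tau_{\by^n}$ are then linearly independent. There are only finitely many choices. So there are $w_1,\dots,w_n\in\cS$ such that
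\begin{equation}\label{det}
\det\big(\tau_{\by^i}(w_k)\big)_{i,k=1}^n\ne0\qquad\text{whenever }\by^i\in A^i\text{ for all }i .
\end{equation}
Put $Y=\bigcup Y^i$.

\emph{Step 2: the nearby eigenfunctions.}
For $p$ near $p_0$ let
\[
\theta_p(x)=x+\sum_\ell(X_\ell-X^0_\ell)\zeta_\ell(x).
\]
Here $\zeta_\ell$ is supported in a small ball around the nucleus $X_\ell^0$ of $p_0$, and $\zeta_\ell(X^0_\ell)=1$. We take the balls so small that the associated unitary $U_p$ does not change functions near $Y$.

For $(w,p)$ near $(w_0,p_0)$, let $\widetilde\Pi(w,p)$ be the Riesz projection of $U_pH(v_p+w)U_p^{-1}$ for a small circle around $E$. The functions $\phi_a=U_p^{-1}\widetilde\Pi(w,p)\psi_a$ form a basis of the corresponding spectral subspace of $H(v_p+w)$. For $c\in\R^\mu$ set
\[
f(\bx;w,p,c)=\sum_ac_a\phi_a(\bx).
\]

By Lemma~\ref{twist}, the restrictions of the $\phi_a$ to a neighbourhood of $Y$ depend smoothly in $L^2$ on $p$, and on $w$ along any finite-dimensional subspace. They solve an elliptic system $(-\Delta+V)\phi_a=\sum_bM_{ab}\phi_b$, where the matrix $M$ has the same smooth dependence. By interior elliptic estimates,
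\[
f\Big(\bx;\,w+\sum_ks_kw_k,\,p,\,c\Big)
\]
is $C^\infty$ in $(\bx,s,p,c)$ for $\bx$ near $Y$, and its derivatives are also continuous in $w$. At $w=w_0$, $s=0$, $p=p_0$, $c=c^0$, first order perturbation theory gives $\partial_{s_k}f=\tau_\bx(w_k)$.

Now let $(w',p,\psi')\in\cX$ be close to $(w_0,p_0,\psi)$. By Lemma~\ref{compact} its eigenvalue is close to $E$. So $\psi'=f(\cdot;w',p,c)$ with $c$ close to $c^0$. As $\psi'$ is not linked, Proposition~\ref{tree} gives a singular zero $\by^i\in Y^i$ of $\psi'$ for each $i$.

Since $\psi'$ is $C^1$-close to $\psi$ on $Y$, each $\by^i$ is close to $A^i$. By \eqref{det}, the matrix $\big(\partial_{s_k}f(\by^i;w',p,c)\big)_{i,k}$ is invertible. We choose $\mathcal O$ so small that all of this holds on $\mathcal O$.

\emph{Step 3: Sard's theorem.}
Fix $w\in\operatorname{pr}(\mathcal O)$. For $\by^i$ near $Y^i$, small $s$, and $(p,c)$ near $(p_0,c^0)$, consider the smooth map
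\[
\mathcal F(\by^1,\dots,\by^n,s,p,c)=\Big(f\big(\by^i;\,w+\textstyle\sum_ks_kw_k,\,p,\,c\big)\Big)_{i=1}^n\in\R^n .
\]
The set $\mathcal M=\{\mathcal F=0,\ \det\partial_s\mathcal F\ne0\}$ is a manifold.

Suppose that $w+\sum s_kw_k\in\operatorname{pr}(\mathcal O)$. By Step 2 there is a point of $\mathcal M$ with this $s$ at which all $\by^i$-derivatives of $\mathcal F$ vanish. The tangent vectors to $\mathcal M$ at this point satisfy
\[
ds=-(\partial_s\mathcal F)^{-1}\big(\partial_p\mathcal F\,dp+\partial_c\mathcal F\,dc\big).
\]
So the map $s:\mathcal M\to\R^n$ has rank at most $4L+\mu<n$ there. By Sard's theorem such values of $s$ form a null set. Hence $w$ is not an interior point of $\operatorname{pr}(\mathcal O)$.
\end{proof}

This completes the proof of Theorem~\ref{main}. \qed

\subsection{Proof of Theorem~\ref{weak}}
Let $\varphi_1>0,\varphi_2,\dots$ be real orthonormal eigenfunctions of $-\Delta+v_p$ with eigenvalues $e_1,e_2,\dots$. Since the shells are closed, the lowest eigenvalue $E_0$ for $\lambda=0$ is isolated and simple. Its eigenfunction is
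\[
\psi_0=D_1(x_1,\dots,x_{N_1})\,D_2(x_{N_1+1},\dots,x_N),
\]
where $D_i$ is the Slater determinant of $\varphi_1,\dots,\varphi_{N_i}$. By analytic perturbation theory and elliptic estimates, the ground state for small $\lambda$ is simple and satisfies
\begin{equation}\label{expand}
\psi_\lambda=\psi_0+\lambda\psi_1+O(\lambda^2)
\end{equation}
locally uniformly in $\Omega$.

If $N_i\ge2$, then $D_i$ is linked. This is trivial for $N_i=2$, and for $N_i\ge3$ it follows from Proposition~\ref{slater} and Lemma~\ref{rank}. By Lemma~\ref{tiling}, the sets $\{\pm D_i>0\}$ are connected. This proves the statement for $\lambda=0$.

Removing $\Sigma$ does not disconnect a connected open set, so all paths below can be taken in $\Omega$. If $\min(N_1,N_2)\le1$, then $\psi_0$ is linked, and by \eqref{expand} so is $\psi_\lambda$ for small $\lambda$.

Now let $N_1,N_2\ge2$, and put
\[
S=\{D_1=D_2=0,\ \nabla D_1\ne0,\ \nabla D_2\ne0\}.
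\]

\begin{lem}\label{cusp}
The function $\psi_1$ does not vanish identically on $S\cap\Omega$.
\end{lem}

Assume the lemma. By antisymmetry there is $\by\in S\cap\Omega$ with $\psi_1(\by)>0$. Choose a curve $\gamma(t)$, $|t|\le t_0$, in $\Omega$ through $\by$, along which $D_1=D_2=t$ and $\psi_1>0$. On this curve
\[
\psi_\lambda=t^2+\lambda\psi_1+O(\lambda^2)>0
\]
for small $\lambda>0$.

For $g\in\G^+$, the point $g\gamma(t_0)$ lies in one of the connected sets $\{D_1>0,D_2>0\}$ and $\{D_1<0,D_2<0\}$. It can therefore be joined to $\gamma(t_0)$ or to $\gamma(-t_0)$ by a path on which $\psi_0>0$. On these finitely many paths $\psi_\lambda>0$ for small $\lambda$. Hence $\psi_\lambda$ is linked, and Lemma~\ref{tiling} gives the theorem.

\begin{proof}[Proof of Lemma~\ref{cusp}]
We first find a point of $S$ at which two electrons of opposite spin coincide. Let $\Phi=(\varphi_1,\dots,\varphi_{N_1})$. For generic $x$, the vector $\Phi(x)$ and one of its first derivatives are linearly independent, and they can be completed to a basis by values of $\Phi$. Hence, for generic $(x,x_3,\dots,x_{N_1})$, we have $D_1=0$ and $\nabla_1D_1=-\nabla_2D_1\ne0$ at $x_1=x_2=x$.

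We move $x_2$ slightly away from $x$ within $\{D_1=0\}$. We do the same for $D_2$, keeping $x_N=x$ and moving $x_{N-1}$. This gives a point $\bx^*\in S$ whose only coalescence is $x_1=x_N$, and at which $\nabla_1D_1$, $\nabla_2D_1$, $\nabla_{N-1}D_2$ and $\nabla_ND_2$ are all non-zero.

Use orthonormal coordinates $(z,y)$ centred at $\bx^*$, with $z=(x_1-x_N)/\sqrt2$. Near $\bx^*$ the function $q=\widehat{v_p}-E_0$ is smooth, and
\[
(-\Delta+q)\sqrt2\,\psi_1=-\frac{\psi_0}{|z|}+\text{smooth}.
\]
For smooth $B$ we have
\[
(-\Delta+q)(|z|B)=-\frac{\mathcal KB-|z|^2qB}{|z|},\qquad
\mathcal K=2+2z\cdot\nabla_z+|z|^2\Delta .
\]
On homogeneous polynomials of degree $k$ in $z$, the operator $2+2z\cdot\nabla_z+|z|^2\Delta_z$ has the positive eigenvalues $(k+1)(k+2)-l(l+1)$, where $l\le k$. Solving degree by degree in $z$, we find a smooth $B$ with $\mathcal KB-|z|^2qB=\psi_0+O(|z|^6)$. By elliptic regularity,
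\begin{equation}\label{C3}
\sqrt2\,\psi_1-|z|B\in C^3\quad\text{near }\bx^* .
\end{equation}

Write the differentials of $D_1$ and $D_2$ at $\bx^*$ as $a\cdot z+\alpha(y)$ and $b\cdot z+\beta(y)$. Then $a,b\ne0$. The two gradients are orthogonal, so $a\cdot b+\nabla\alpha\cdot\nabla\beta=0$.

The operator $\mathcal K$ preserves the total degree of polynomials and is injective on them. So the Taylor series of $B$ starts with the quadratic polynomial $Q$ solving $\mathcal KQ=(a\cdot z+\alpha)(b\cdot z+\beta)$. Direct substitution shows that
\[
Q=\frac{\alpha\beta}2+\frac{\alpha\,b\cdot z+\beta\,a\cdot z}4+\frac{(a\cdot z)(b\cdot z)}6+\frac{a\cdot b}{18}|z|^2 .
\]
On the tangent space of $S$ we have $\alpha=-a\cdot z$ and $\beta=-b\cdot z$, and therefore
\[
Q=\tfrac16(a\cdot z)(b\cdot z)+\tfrac1{18}(a\cdot b)|z|^2 .
\]
This quadratic form in $z$ is not zero. Moreover, $z$ takes all values on the tangent space, because $\nabla_2D_1\ne0$ and $\nabla_{N-1}D_2\ne0$. So there is a smooth curve in $S$ through $\bx^*$ along which $|z|B=c|t|^3+O(t^4)$ with $c\ne0$. By \eqref{C3}, $\psi_1$ cannot vanish on this curve for all small $t\neq0$.
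\end{proof}

This completes the proof of Theorem~\ref{weak}. \qed

\appendix
\section{Nodal domains of Slater determinants}
Here $\G=\mathfrak S_n$. We show that a Slater determinant is linked unless its orbitals are essentially one-dimensional. The proof borrows the idea of a Lefschetz pencil from algebraic geometry.

\begin{prop}\label{slater}
Let $\varphi_1>0,\varphi_2,\dots,\varphi_n$, with $n\ge3$, be linearly independent analytic functions on a connected open subset of $\R^3$. Assume that the gradients of $\varphi_2/\varphi_1$ and $\varphi_3/\varphi_1$ are linearly independent at some point. Then $\det(\varphi_a(x_j))$ is linked.
\end{prop}
\begin{proof}
Take the two ratios as the first two coordinates $t_1,t_2$ in a small coordinate box. Choose $n$ points in the box, with distinct $(t_1,t_2)$, at which the determinant is non-zero. Choose a polynomial graph $t_3=\gamma(t_1,t_2)$ in the box which passes very close to these points. The $\varphi_a$ remain linearly independent on this surface, and it suffices to show that the restricted determinant is linked.

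After dividing by $\varphi_1$, we have a rectangle $B\subset\R^2$ and an analytic map $\Phi=(1,t_1,t_2,\dots):B\to\R^n$ whose values span $\R^n$. Let $D=\det(\Phi(x_1),\dots,\Phi(x_n))$. By Proposition~\ref{tree} it suffices to show that the singular zeros of $D$ form a thin subset of $B^n$.

Suppose instead that they contain a submanifold of codimension at most $2$. After renumbering, the projection $\bx\mapsto y=(x_3,\dots,x_n)$ is a submersion on part of this submanifold. Then $D(\cdot,\cdot,y)$ has uncountably many singular zeros for every $y$ in a non-empty open set $U$.

We may shrink $U$ so that, for each $j\ge3$, the vectors
\[
\Phi(x_3),\dots,\Phi(x_n),\ \partial_1\Phi(x_j),\ \partial_2\Phi(x_j)
\]
form a basis of $\R^n$. Indeed, their determinant is analytic in $y$. It is not identically zero, since $\Phi,\partial_1\Phi,\partial_2\Phi$ are independent and the values of $\Phi$ span $\R^n$.

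Let $a_1,a_2$ be a basis of $\{\Phi(x_3),\dots,\Phi(x_n)\}^\perp$, and put $f_k=a_k\cdot\Phi$. Then
\[
D(x_1,x_2,y)=c\,\big(f_1(x_1)f_2(x_2)-f_2(x_1)f_1(x_2)\big),\qquad c\ne0 .
\]
The points $x_3,\dots,x_n$ are non-degenerate zeros of $(f_1,f_2)$. By the implicit function theorem, the pairs $(a_1,a_2)$ arising from $y\in U$ fill an open subset of $\R^{2n}$.

Write $Jf=(f,\nabla f)\in\R^3$. At each point of $B$ the map $a\mapsto J(a\cdot\Phi)$ is onto. By transversality we can therefore choose $y\in U$ so that:
\begin{itemize}
\item the set $B_0=\{f_1=f_2=0\}$ consists of non-degenerate zeros;
\item the set $B_1$ where $Jf_1$ and $Jf_2$ are linearly dependent, a condition of codimension $2$, is countable.
\end{itemize}
Then $B_0$ is also countable, and it is disjoint from $B_1$.

At a singular zero $(x_1,x_2)$ we have $f_2(x_2)Jf_1(x_1)=f_1(x_2)Jf_2(x_1)$. So $x_1\in B_1$ or $x_2\in B_0$. In the same way, $x_2\in B_1$ or $x_1\in B_0$. Hence $(x_1,x_2)$ lies in the countable set $B_0^2\cup B_1^2$, which is a contradiction.
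\end{proof}

\section{Ratios of molecular orbitals}
In this appendix we use the nuclear cusp to verify the hypothesis of Proposition~\ref{slater}.

\begin{lem}\label{rank}
Let $L\ge1$, and let $\varphi_1,\varphi_2,\varphi_3$ be orthonormal eigenfunctions of $-\Delta+v_p$ with eigenvalues $e_1,e_2,e_3$. Then the gradients of $u=\varphi_2/\varphi_1$ and $\tilde u=\varphi_3/\varphi_1$ are linearly independent at some point other than a nucleus.
\end{lem}
\begin{proof}
With $\mu=e_2-e_1>0$ we have
\begin{equation}\label{ratio}
\Delta u+2\nabla\log\varphi_1\cdot\nabla u+\mu u=0 .
\end{equation}
The same equation holds for $\tilde u$ with $\tilde\mu=e_3-e_1$. Suppose that the two gradients are everywhere parallel. Then $\tilde u=g(u)$ in some open set, and $g''\not\equiv0$ by linear independence. The two equations give $g''(u)|\nabla u|^2=\mu ug'(u)-\tilde\mu g(u)$. So $|\nabla u|^2$ is a function of $u$ there. By analyticity,
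\begin{equation}\label{straight}
\big((\nabla^2u)\nabla u\big)\times\nabla u=0
\end{equation}
away from the nuclei. In other words, the gradient lines of $u$ are straight.

Place a nucleus, of charge $Z$, at the origin. Near it each $\varphi_a$ has the form $A+|x|B$ with $A$ and $B$ analytic \cite[Theorem 1.1]{KS}. Hence
\[
u=u_0+u_k+u_{k+1}+\cdots,\qquad k\ge1,\quad u_k\ne0,
\]
where $u_m$ is a homogeneous polynomial of degree $m$ in $x$ and $|x|$. Also $2\nabla\log\varphi_1=-Zx/|x|+\text{const}+O(|x|)$. By \eqref{ratio}, $u_k$ is a polynomial in $x$, it is harmonic unless $k=2$, and
\begin{equation}\label{next}
\Delta u_{k+1}=Zk\,u_k/|x|+\text{polynomial}.
\end{equation}

Suppose $k=1$, say $u_1=a\cdot x$. Then the odd part of $u_2$ is $\frac Z4|x|\,a\cdot x$. The leading term of \eqref{straight} forces $\nabla\big(a\cdot\nabla(|x|\,a\cdot x)\big)$ to be parallel to $a$. This fails when $x\perp a$. So $k\ge2$.

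Now $u_k$ itself satisfies \eqref{straight}. By homogeneity, $|\nabla u_k|^{2k}=Cu_k^{2k-2}$, so all zeros of $u_k$ are singular. By Hopf's lemma, a non-constant harmonic polynomial has a zero which is not singular. Therefore $k=2$. The same identity then gives $u_2=c|Px|^2$, where $c\ne0$ and $P\ne0$ is an orthogonal projection.

Suppose $P\ne1$. Write $|Px|^2=\alpha|x|^2+h$ with $\alpha>0$ and $h$ harmonic. By \eqref{next}, the even part of $u_3$ is $Zc|x|(\alpha|x|^2/6+h/3)$. On $\ker P$ this equals $-Zc\alpha|x|^3/6$. So there is $e\in\ker P$ with $e\cdot\nabla u_3(e)=3u_3(e)\ne0$.

Choose $e'\in\Ran P$ with $2ce'+P\nabla u_3(e)\ne0$. At $x=\varepsilon e+\varepsilon^2e'$ we have, as $\varepsilon\downarrow0$,
\[
\varepsilon^{-2}\nabla u\to2ce'+\nabla u_3(e),\qquad\nabla^2u\to2cP .
\]
The limiting vector is not an eigenvector of $P$, which contradicts \eqref{straight}.

Thus $P=1$, and $u$ has a non-degenerate extremum at the nucleus. The nearby gradient lines are straight and run into the nucleus. So $u$ is radial near the nucleus, and by analyticity it is radial everywhere.

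This holds for each nucleus, and $u$ is not constant, so $L=1$. Then $\varphi_1,\varphi_2,\varphi_3$ are all radial. But they belong to the two lowest levels of hydrogen, which contain only two independent radial states. This contradiction proves the lemma.
\end{proof}

\end{document}
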